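\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Hub}{\mathrm{Hub}}
\newcommand{\Extend}{\mathsf{Extend}}
\newcommand{\Insert}{\mathsf{Insert}}

\title{A Polynomial Gap Between\\ Deterministic and Randomized Generalized Sorting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{generalized sorting problem}, the $n$ vertices of a known graph $G$ have a hidden total ordering in which consecutive vertices are adjacent. The task is to find this ordering while comparing only adjacent vertices. Recent work of Khanna, Putterman, and Song, sharpened by Daliri and Mackey, shows that a randomized algorithm needs only $O(n\log n)$ comparisons, as in ordinary sorting. Khanna, Putterman, and Song asked whether a deterministic algorithm can achieve $\tilde O(n)$.

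We prove that it cannot. There are explicit bipartite graphs on which every deterministic algorithm makes $n^{1+\Omega(1)}$ comparisons. This is the first lower bound for the problem that exceeds $n\log n$ asymptotically, and it shows that randomness saves a polynomial factor. We also give a deterministic algorithm that makes $O(n^{3/2}\sqrt{\log n})$ comparisons on every graph. No subquadratic deterministic bound was known.
\end{abstract}

\tableofcontents
\pagebreak

\section{Introduction}

An instance of \emph{generalized sorting} consists of a known undirected graph $G=(V,E)$, with $n$ vertices and $m$ edges, and a hidden total ordering $\pi$ of $V$. A query names an edge and learns which endpoint comes first in $\pi$. The ordering is promised to be \emph{valid}, meaning that any two consecutive vertices are adjacent in $G$. The goal is to recover $\pi$ with few queries.

The problem is the case of costs $1$ and $\infty$ in the priced information model of Charikar et al.~\cite{CFG}. Complete graphs give ordinary sorting, and complete bipartite graphs give a version of the nuts and bolts problem. In both cases, randomness is convenient but unnecessary. For nuts and bolts this was hard to prove: a series of papers \cite{ABFKNO,ABF,KMS} used expanders to reach a deterministic $O(n\log n)$ bound.

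For arbitrary graphs, all progress has come from randomized algorithms. Huang, Kannan, and Khanna \cite{HKK} achieved $\tilde O(n^{3/2})$ queries, and asked whether $n^{1+\Omega(1)}$ queries are necessary. Lu, Ren, Sun, and Zhang \cite{LRSZ} showed that $O(n\log n+w)$ queries suffice given a predicted orientation of $G$ with $w$ errors. Building on this, Kuszmaul and Narayanan \cite{KN} obtained $O(\sqrt{mn}\log n)$, and Behnezhad and Ferrante \cite{BF} obtained $\tilde O(n^{4/3})$. Khanna, Putterman, and Song \cite{KPS} reached $O(n\log^4 n)$, a bound that Mumey then matched in polynomial time (see \cite{DM}). Finally, Daliri and Mackey \cite{DM} proved the optimal bound of $O(n\log n)$ expected queries.

Much less is known about deterministic algorithms. Banerjee and Richards \cite{BR} use $O((n+f)\log n)$ queries when only $f$ pairs are forbidden, and Lu et al.~\cite{LRSZ} use $O(nw)$ queries given a prediction with $w\ge1$ errors. To our knowledge, the best deterministic bounds for arbitrary graphs were the immediate ones, $\Omega(n\log n)$ and $O(n^2)$. Of the three questions posed in \cite{KPS}, this leaves one open:

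\begin{center}
\emph{Can generalized sorting be done deterministically with $\tilde O(n)$ queries,\\ or is randomness essential?}
\end{center}

\subsection{Our Main Result}

We show that randomness is essential.

\begin{theorem}\label{thm:main}
There is a constant $\varepsilon>0$ such that, for every sufficiently large $n$, there is an explicit bipartite graph on $n$ vertices on which every deterministic generalized sorting algorithm makes at least $n^{1+\varepsilon}$ queries for some valid ordering.
\end{theorem}

The algorithm may be tailored to the graph and may use unlimited computation. Thus the question of \cite{HKK}, whose answer is negative for randomized algorithms \cite{KPS}, has a positive answer for deterministic ones. The algorithm of \cite{DM} never errs, so the polynomial gap already holds against zero-error algorithms. Our exponent is very small: the proof gives $\varepsilon=10^{-16}$, with constants chosen to make it easy to check.

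We complement the lower bound with a subquadratic deterministic algorithm, obtained by derandomizing the approach of \cite{LRSZ,KN}.

\begin{theorem}\label{thm:upper}
There is a deterministic algorithm that solves generalized sorting on every graph with $O(\sqrt{mn\log n})=O(n^{3/2}\sqrt{\log n})$ queries.
\end{theorem}

\paragraph{A Brief Overview of Techniques}
We prove Theorem~\ref{thm:main} by an adversary argument. The graph is made of $\Theta(N)$ paths of length $\Theta(K)$, called \emph{units}. Half of the units are \emph{lower} and half are \emph{upper}, and every edge between units joins a lower unit to an upper one. By default, the adversary answers that the lower unit comes first. We then say that the two units are \emph{locked}.

These answers cannot go on for long. Every lower unit but the first needs an upper vertex as its predecessor, so some upper units must come early. The adversary therefore builds a prefix of the ordering as it goes, and symmetrically a suffix. An upper unit in the prefix offers $K$ \emph{slots} between its vertices, and each slot can hold an adjacent lower unit. However, an upper unit can enter the prefix only after all the units locked with it have entered. An algorithm with a superlinear budget can give every unit $\Delta\gg K$ locks. It then appears to cost $\Delta$ slots to gain $K$, so the adversary should run out.

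To overcome this, we give each unit a \emph{type} in a Hamming cube and connect units with nearby types. This geometry has two useful properties, each holding with polynomial parameters.
\begin{enumerate}
\item For a type deep inside a random Hamming ball, any $\Delta$ given neighbors probably lie in the ball too. So placing all lower units of one small ball frees many upper units at once, at an average cost far below $K$.
\item Any set of types that is not tiny is adjacent to almost all types. So the new slots are usable by almost all lower units, including those of the next ball.
\end{enumerate}
The first property concerns typical neighbors. The second comes from rare neighbors, and which neighbors are rare depends on the ball. The adversary picks the ball after it has seen the queries, and this is how it exploits determinism. Related uses of high-dimensional geometry appear in Ruzsa's niveau sets \cite{Ruzsa} and in the dense Ruzsa--Szemer\'edi graphs of Alon, Moitra, and Sudakov \cite{AMS}.

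The adversary works in rounds, and at the end of each round it spends its old slots to obtain new ones. Within a round, the algorithm might concentrate on a few units and eliminate all their possible predecessors. To prevent this, the adversary maintains a Hall-type expansion condition and moves any endangered unit to the prefix or suffix in time. This part borrows the tight-set argument of Friedman and Pippenger \cite{FP}, the idea of expander pruning \cite{SW}, and the cup game \cite{DS,LO}.

\subsection{Future Directions}

\begin{enumerate}
\item \textbf{The deterministic exponent.} It lies between $1+\varepsilon$ and $3/2$. Can the lower bound be raised substantially? Can the $\tilde O(n^{4/3})$ bound of \cite{BF} be matched deterministically?
\item \textbf{Running time.} The algorithm of Theorem~\ref{thm:upper} uses exhaustive search. Is there a deterministic polynomial-time algorithm with $n^{2-\Omega(1)}$ queries?
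\end{enumerate}

\section{Overview}\label{sec:overview}

We first fix the parameters. Let $L=4\cdot10^6$, let $k$ be a sufficiently large integer, and put
\[
s=2^k,\qquad d=66L^2k,\qquad M=2^d,\qquad N=4^d.
\]
The remaining parameters are listed below with their roles. Note that $N=W^{4L}$ and $\log N=O(\log s)$.
\begin{center}
\begin{tabular}{ll}
$K=s^5$ & slots in a unit\\
$\Delta=s^8$ & bound on the locks of a unit between rounds\\
$q=Ns^{-9}$ & queries in a round\\
$b=Ns^{-16}$ & units placed in a round, up to a constant factor\\
$r=s^{15}$ & number of rounds with queries\\
$W=s^{33L}$ & bound on the units placed in one operation\\
$\Gamma=W^2$ & expansion factor\\
$\xi=W^{-4}$ & density of exceptional types
\end{tabular}
\end{center}

\begin{definition}[The hard graph]
A \emph{type} is an element of $\{0,1\}^d$. Two types, possibly equal, are \emph{adjacent} if their Hamming distance is at most $d/1000$. A \emph{unit} is a path $v_1,\dots,v_{2K+2}$. Its $K$ \emph{slots} are the gaps between $v_{2i}$ and $v_{2i+1}$, for $1\le i\le K$.

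For each type, the graph $G_k$ has $M$ units of each of four kinds: \emph{plain lower} units, \emph{lower hubs}, \emph{plain upper} units, and \emph{upper hubs}. Thus there are $N$ units of each kind. A lower unit and an upper unit are \emph{close} if their types are adjacent. They are \emph{joined} if they are close or if both are hubs. Between two joined units, $G_k$ has all edges whose endpoints have indices of opposite parity. There are no other edges between units.
\end{definition}

The parity of the indices shows that $G_k$ is bipartite. It has $n_k=8N(K+1)$ vertices. Reversing all orders and exchanging ``lower'' with ``upper'' preserves the construction. Every definition and claim about one side therefore has a \emph{mirror image}, which we use freely.

The adversary keeps two sequences of vertices, the \emph{front} and the \emph{back}, both initially empty. Each consists of whole units, which we call \emph{placed}. All other units are \emph{live}. Every query is answered according to the \emph{provisional ordering}
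\[
\text{front}\ \prec\ \text{live lower units}\ \prec\ \text{live upper units}\ \prec\ \text{back},
\]
in which the vertices of each unit appear in the order $v_1,\dots,v_{2K+2}$. A query \emph{involves} the units containing its endpoints, so it involves at most one unit on each side. Two distinct units are \emph{locked} if both are live and some query has involved both.

\begin{definition}[Moves]\label{def:moves}
The front is changed only by the following moves, and the back only by their mirror images.
\begin{itemize}
\item $\Extend(g,C,u)$. Here $g$ is a live lower hub, $u$ is a live upper hub, and $C$ is a set of at most $K$ live plain upper units close to $g$. No unit of $C\cup\{u\}$ may have a lock. The move appends $g$ to the front, with the units of $C$ in distinct slots of $g$, and then appends $u$.
\item $\Insert(x,y)$. Here $x$ is a live lower unit, and $y$ is an upper unit in the front that is close to $x$ and has an empty slot. No query may have involved $x$ since $y$ was placed. The move puts $x$ into an empty slot of $y$.
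\end{itemize}
A \emph{front stock} is a set of plain upper units in the front, all placed after the latest query, with at least $s^2b/20$ empty slots in total. A \emph{back stock} is the mirror image.
\end{definition}

The proof has two components.

\paragraph{Surviving the rounds.} The first shows that the adversary can answer many queries while placing few units.

\begin{lemma}\label{lem:rounds}
The adversary has a strategy consisting of a round $0$ without queries, followed by rounds $1,\dots,2r$ in each of which it answers up to $q$ arbitrary queries. Each round places at most $11b$ units, and ends with a front stock and a back stock made of units placed in that round.
\end{lemma}

\paragraph{Completing the ordering.} The second shows that the answers are consistent with the promise and do not determine the ordering.

\begin{lemma}\label{lem:complete}
If this strategy is run with no queries after round $r$, then two distinct valid orderings of $G_k$ agree with all its answers. Both start with a fixed vertex that does not depend on the queries.
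\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the two lemmas, a deterministic algorithm for $G_k$ needs more than $rq=Ns^6\ge s\,n_k/9$ queries. Given $n$, take the largest $k$ with $n_k\le n$. Attach a path of $n-n_k$ new vertices to the fixed first vertex, and let this path come first in the ordering. The graph stays bipartite, and the same number of queries is needed. We have $n=O(n_k)$ and $n_k\le 9s^{132L^2+5}$. Since $132L^2+5<3\cdot10^{15}$, the lower bound exceeds $n^{1+10^{-16}}$ for large $n$.
\end{proof}

\section{Repeated Restocking for a Deterministic Lower Bound}

In this section we prove Lemmas~\ref{lem:rounds} and~\ref{lem:complete}. We begin with the geometry of the types.

\subsection{Analyzing the Types}

For a set $A$ of types, let $\mu(A)=|A|/2^d$ be its density, and let $A^+$ be the set of types adjacent to some member of $A$.

\begin{claim}\label{clm:types}
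The following hold.
\begin{enumerate}
\item If $\mu(A)>\xi$, then $\mu(A^+)\ge1-\xi$.
\item If $\mu(A)\le\xi$, then $\mu(A^+)\ge\mu(A)/(6\xi)$.
\item There is a random set $X$ of types, always with $\mu(X)\le s^{-16}$, such that any set of at most $\Delta$ types with a common neighbor is contained in $X$ with probability at least $s^{-19}/2$.
\end{enumerate}
\end{claim}

\begin{proof}
For the first item, let $f$ be the Hamming distance from a uniformly random type to $A$. By the bounded differences inequality \cite{McD}, each of the events $f\le\E f-d/2000$ and $f\ge\E f+d/2000$ has probability at most $e^{-d/(2\cdot10^6)}\le2^{-2d/L}=\xi$. Since $\Pr[f=0]>\xi$, we get $\E f<d/2000$. Hence $\Pr[f>d/1000]\le\xi$.

For the second item, assume $A\ne\emptyset$ and let $j=\lceil2\xi/\mu(A)\rceil\le3\xi/\mu(A)$. The union of $j$ independent random translates of $A$ has expected density at least $1-e^{-2\xi}>\xi$. Fix such a union $B$ with $\mu(B)>\xi$. Translations preserve adjacency, so $j\mu(A^+)\ge\mu(B^+)\ge1/2$ by the first item.

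For the third item, let $h=\lceil3\sqrt{d\ln s}\,\rceil$. Choose a uniformly random type $\theta$, and put
\[
X=\{a:\dist(a,\theta)\le d/2-0.95h\}.
\]
By Hoeffding's inequality, $\mu(X)\le\exp(-2(0.95h)^2/d)\le s^{-16}$.

Let $a$ be the common neighbor, and let $\mathcal Y$ be the event $\dist(a,\theta)=d/2-h$. Write $\beta=h/d$, so that $\beta<10^{-3}$ and $\beta^2d=(9+o(1))\ln s$. The binary entropy, in nats, satisfies
\[
\ln2-H(1/2-\beta)=\sum_{i\ge1}\frac{(2\beta)^{2i}}{2i(2i-1)}\le\frac{2\beta^2}{1-4\beta^2}.
\]
The standard bound $\binom{d}{pd}\ge e^{dH(p)}/(d+1)$ now gives $\Pr[\mathcal Y]\ge s^{-18.1}/(d+1)\ge s^{-19}$.

Condition on $\mathcal Y$. Let $a'$ differ from $a$ in $j$ coordinates, where $1\le j\le d/1000$, and let $z$ be the number of these coordinates in which $\theta$ differs from $a$. Then
\[
\dist(a',\theta)=d/2-h+j-2z,\qquad j-2\E z=2jh/d\le0.002h.
\]
So $a'\notin X$ requires $z<\E z-0.024h$. The variable $z$ is hypergeometric, and Hoeffding's inequality holds for sampling without replacement \cite{Hoe}. Therefore
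\[
\Pr[a'\notin X\mid\mathcal Y]\le\exp\left(-2(0.024h)^2/j\right)\le\exp(-h^2/d)\le s^{-9}.
\]
Also, $\mathcal Y$ implies $a\in X$. By a union bound, the given types all lie in $X$ with probability at least $s^{-19}(1-\Delta s^{-9})\ge s^{-19}/2$.
\end{proof}

For a set $Z$ of units on one side, let $\Hub(Z)$ be the set of hubs on the other side that are close to some member of $Z$. We say that a unit is close to a slot if it is close to the unit containing that slot. The first item above will be used in three forms.

\begin{claim}\label{clm:reach}
The following hold.
\begin{enumerate}
\item If $\mu(A)>\xi$, then at most $2\xi N$ lower units have a type outside $A^+$.
\item If $Z$ is a set of more than $2\xi N$ lower units, then $|\Hub(Z)|\ge(1-\xi)N$.
\item Given any $b$ slots of plain upper units, at most $2\xi N$ lower units are close to none of them.
\end{enumerate}
\end{claim}

\begin{proof}
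Each type has $2M$ lower units and $M$ upper hubs, so the first two items follow from Claim~\ref{clm:types}(1). The plain upper units of one type have $KM$ slots. Hence the types of the given slots have density at least $b/(KN)=s^{-21}>\xi$, and the third item follows from the first.
\end{proof}

\subsection{Keeping the Answers Consistent}

\begin{claim}\label{clm:consistent}
After any sequence of queries and moves, the provisional ordering agrees with all answers given so far. If the front and back are nonempty and no unit is live, then the provisional ordering is valid.
\end{claim}

\begin{proof}
We check that no move reverses a queried edge. The order within a unit never changes, and there are no edges between distinct lower units. So an edge reversed by $\Extend(g,C,u)$ must join a unit of $C\cup\{u\}$ to a lower unit that was live before the move. No such edge has been queried, because $C\cup\{u\}$ has no locks.

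An edge reversed by $\Insert(x,y)$ joins $x$ to an upper unit $y'$ of the front that has a vertex after the chosen slot. Upper units enter the front only through $\Extend$, which works at the end of the front. Hence $y'$ was placed no earlier than $y$. A query between $x$ and $y'$ would have been made before $y$ was placed, by the condition on $\Insert$. Then $y'$ would have been locked with $x$ just before $y'$ was placed, which $\Extend$ forbids.

For the second statement, a nonempty front always ends with the last vertex of an upper hub, and every upper hub is joined to every lower hub. It follows that each new consecutive pair created by a move consists of an even-indexed vertex of one unit and an odd-indexed vertex of a joined unit. So the front is a path in $G_k$, and likewise the back. Finally, the back starts with the first vertex of a lower hub, which is adjacent to the last vertex of the front.
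\end{proof}

\subsection{Setting Up the Rounds}

Call a set of units \emph{small} if it lies on one side and has at most $N/(2\Gamma)$ members. The following conditions will hold at the end of each round.
\begin{enumerate}[label=(G\arabic*)]
\item Every live unit has been involved in at most $\Delta$ queries.
\item For every small set $Z$ of live units, $\Hub(Z)$ contains at least $\Gamma|Z|$ live hubs.
\item There are a front stock and a back stock made of units placed in this round.
\end{enumerate}

\paragraph{Round 0.} For each type, perform $Ms^{-24}$ moves $\Extend(g,C,u)$ with $|C|=K$, using only units of that type. Do the same at the back. This places $2Ns^{-24}(K+2)\le b$ units, and creates a stock with $Ns^{-24}K^2=s^2b$ empty slots at each end. Thus (G1) and (G3) hold.

To check (G2), let $A$ be the set of types of a small set $Z$, so that $\mu(A)\ge|Z|/(2N)$. At least $3/4$ of the hubs of each type and side are live, so $\Hub(Z)$ contains at least $\frac34N\mu(A^+)$ live hubs. By Claim~\ref{clm:types}, this is at least $|Z|/(16\xi)$ if $\mu(A)\le\xi$, and at least $N/2$ otherwise. Both quantities are at least $\Gamma|Z|$.

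\paragraph{Later rounds.} Now fix a round $t$ with $1\le t\le2r+1$. (Round $2r+1$ is used only in Section~\ref{sec:conclude}.) Assume that each earlier round placed at most $11b$ units and ended with (G1)--(G3). We call the stocks from round $t-1$ the \emph{old stocks}.

The round is a sequence of \emph{operations}. An operation is either one query or a sequence of moves that places at most $W$ units. We analyze the round under the standing assumption that
\begin{equation}\label{eq:budget}
\text{at most $12b$ units have been placed so far in this round.}
\end{equation}
Claim~\ref{clm:budget} will show that this assumption never fails. Since $rb=N/s$, it implies that at most $N/10$ units are placed in total.

A unit is \emph{fresh} if it is live and no query of the current round has involved it. Every lock on a fresh unit comes from an earlier round. By (G1), this has two consequences:
\begin{equation}\label{eq:degree}
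\begin{gathered}
\text{a fresh unit has at most $\Delta$ locks, and}\\
\text{any unit is locked with at most $\Delta$ fresh units.}
\end{gathered}
\end{equation}

A type is \emph{rich} if the units of that type in the old front stock currently have at least $W$ empty slots in total. A lower unit is \emph{stranded} if its type is adjacent to no rich type. It is \emph{ready} if it is fresh and not stranded. A ready unit can be inserted into the old front stock, because that stock was placed after all queries of earlier rounds.

\begin{claim}\label{clm:stranded}
At most $2\xi N$ lower units are ever stranded during the round.
\end{claim}

\begin{proof}
By \eqref{eq:budget}, the old front stock has at least $s^2b/20-12b\ge2b$ empty slots. Types that are not rich account for at most $W2^d\le b$ of them. By Claim~\ref{clm:reach}(3), at most $2\xi N$ lower units are stranded at any one time. A stranded unit stays stranded for the rest of the round, since slots are never emptied.
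\end{proof}

We will twice use the following form of the cup game bound \cite{DS,LO}.

\begin{claim}\label{clm:cups}
Consider nonnegative counters that start at zero. In each step, the counters are raised by at most $w$ in total, and then the $p$ largest are reset to zero. Counters may also be lowered at any time. At the end of step $i$, every counter is at most $(w/p)(1+\ln i)$.
\end{claim}

\begin{proof}
Add infinitely many counters that stay at zero. For $j\ge1$, let $a_i(j)$ be the average of the $jp$ largest counters at the end of step $i$, and let $a_i(0)$ be the largest counter. For every $j\ge0$, the value $a_i(j)$ is at most the average of the $(j+1)p$ largest counters just before the reset. Hence $a_i(j)\le a_{i-1}(j+1)+w/((j+1)p)$. Iterating gives $a_i(0)\le(w/p)(1+1/2+\dots+1/i)$.
\end{proof}

\subsection{Evicting a Single Unit}

A unit that is not ready may need a new upper hub to hold it. The units locked with that hub must be placed first, and they may need hubs of their own. Expansion bounds the depth of this recursion by a constant.

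\begin{lemma}\label{lem:evict}
Suppose that for every small set $Z$ of live lower units, $\Hub(Z)$ contains at least $\Gamma|Z|/2$ fresh hubs. Then any given live lower unit can be moved to the front by one operation. This operation fills slots only in the old front stock and in hubs that it places itself.
\end{lemma}

We call this operation, or its mirror image, an \emph{eviction}.

\begin{proof}
Let $S_0$ be the set of live lower units that are not ready. By Claim~\ref{clm:stranded}, $|S_0|\le q+2\xi N\le2q$. Given $S_j$, let $B_j$ be the set of fresh upper hubs that are locked with a member of $S_j$, and put
\[
S_{j+1}=\{x\in S_j:\ \Hub(\{x\})\setminus B_j\text{ contains fewer than $W$ fresh hubs}\}.
\]
By \eqref{eq:degree}, $|B_j|\le\Delta|S_j|$. Every small $Z\subseteq S_{j+1}$ therefore satisfies $\Gamma|Z|/2\le\Delta|S_j|+W|Z|$, which gives
\[
|Z|\le\frac{4\Delta|S_j|}{\Gamma}\le\frac{8\Delta q}{\Gamma}=\frac{8N}{s\Gamma}<\frac{N}{2\Gamma}.
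\]
Thus $S_{j+1}$ has no subset of size exactly $N/(2\Gamma)$, an integer, and so it is itself small. Taking $Z=S_{j+1}$ yields $|S_{j+1}|\le4\Delta|S_j|/\Gamma\le|S_j|/W$. Since $|S_0|<N=W^{4L}$, the set $S_{4L}$ is empty.

Define the \emph{rank} of a live lower unit $x$ as the least $j$ with $x\notin S_j$. Units of rank $0$ are ready. A unit of rank $j\ge1$ is close to at least $W$ fresh hubs that are locked only with units of rank less than $j$. Call these hubs its \emph{helpers}.

Build a set $D$ of lower units, starting with the given unit. For each member $x$ of positive rank, choose a helper $u_x$ that has not been chosen before, and add to $D$ the at most $\Delta$ units locked with $u_x$. Ranks decrease along this process, so at all times
\[
|D|\le1+\Delta+\dots+\Delta^{4L}\le2s^{32L}\le W/3.
\]
In particular, an unchosen helper always exists.

Now place the members of $D$ in order of increasing rank. A member of rank $0$ is inserted into the old front stock. This is possible because it was close to at least $W$ empty slots there when the operation began. When we reach a member $x$ of positive rank, its helper $u_x$ has no locks left. We take any live lower hub $g\notin D$, and perform $\Extend(g,\emptyset,u_x)$ and then $\Insert(x,u_x)$. In all, at most $3|D|\le W$ units are placed.
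\end{proof}

\subsection{Maintaining Expansion}

We next ensure that the hypothesis of Lemma~\ref{lem:evict} always holds. The difficulty is that an eviction on one side uses up hubs needed by the other side, which can force further evictions.

The adversary marks some hubs as \emph{available} and some units as \emph{doomed}. At the start of the round, the available hubs are the live ones and no unit is doomed. It maintains the following invariant, which holds initially by (G2).
\begin{enumerate}[label=(I)]
\item For every small set $Z$ of live units that are not doomed, $\Hub(Z)$ contains at least $\Gamma|Z|$ available hubs.
\end{enumerate}
Call such a set $Z$ \emph{tight} if equality holds.

\paragraph{Updating the marks.} After every operation, repeat the following as long as some available hub $u$ is not fresh.
\begin{itemize}
\item If there is no tight set $Z$ with $u\in\Hub(Z)$, make $u$ unavailable.
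\item Otherwise, fix such a set $Z$. By (I) and Hall's theorem, the available hubs in $\Hub(Z)$ can be partitioned into sets $P_x\subseteq\Hub(\{x\})$ of size $\Gamma$, one for each $x\in Z$. Mark the members of $Z$ as doomed, and make all these hubs, including $u$, unavailable.
\end{itemize}
We call $P_x$ the \emph{private set} of $x$. The private sets of the round are pairwise disjoint, and no doomed unit is close to an available hub. When the update ends, every available hub is fresh.

\begin{claim}\label{clm:doomed}
Invariant (I) always holds, and at most $2\xi N$ units on each side are doomed during the round.
\end{claim}

\begin{proof}
Consider the lower side. An unavailable hub has been placed, has been involved in a query of this round, or belongs to a private set. So, as long as at most $4\xi N$ lower units are doomed, at most $N/10+q+4\Gamma\xi N\le N/4$ upper hubs are unavailable. By Claim~\ref{clm:reach}(2), we then have, for every set $Z$ of lower units,
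\begin{equation}\label{eq:large}
|Z|>2\xi N\quad\Longrightarrow\quad\Hub(Z)\text{ contains more than $N/2$ available hubs.}
\end{equation}

We now use induction. An operation does not itself change any marks, so it preserves (I). The first kind of update also preserves (I), because it affects only sets for which the inequality is strict.

Suppose that a tight set $Z$ is doomed. Since $\Gamma|Z|\le N/2$, \eqref{eq:large} gives $|Z|\le2\xi N$. Hence at most $4\xi N$ lower units are doomed after this update, and \eqref{eq:large} still applies. The doomed units are close to no available hub, so in fact there are at most $2\xi N$ of them.

It remains to check (I) for a small set $Z'$ of live lower units that are still not doomed. If $|Z'|>2\xi N$, it follows from \eqref{eq:large}. Otherwise $|Z\cup Z'|\le4\xi N$, so $Z\cup Z'$ is small. Before the update, $\Hub(Z\cup Z')$ contained at least $\Gamma|Z|+\Gamma|Z'|$ available hubs, and exactly $\Gamma|Z|$ of them were in $\Hub(Z)$. The others lie in $\Hub(Z')$ and remain available.
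\end{proof}

\paragraph{Cleaning up.} The \emph{damage} of a live doomed unit $x$ is the number of hubs in $P_x$ that are not fresh. Whenever an update leaves live doomed units, the adversary runs a \emph{cleanup} before anything else happens. It evicts a live doomed unit of largest damage, taken over both sides, and updates the marks. It repeats this until no doomed unit is live.

\begin{claim}\label{clm:cleanup}
The hypothesis of Lemma~\ref{lem:evict} and its mirror image hold at the start of the round and at the end of every update.
\end{claim}

\begin{proof}
If no doomed unit is live, this follows from (I), since available hubs are fresh. So consider a cleanup, starting just before the operation that caused it. Give each unit a counter, equal to its damage if it is live and doomed, and equal to zero otherwise. Initially all counters are zero.

An operation makes at most $W$ units cease to be fresh. Every hub added to a private set in the following update was available, and hence fresh, before the operation. As private sets are disjoint, the operation and its update raise the counters by at most $W$ in total. The next eviction then resets a largest counter. There are at most $4N$ evictions, so Claim~\ref{clm:cups} with $p=1$ shows that the damage never exceeds $W+W(1+\ln(4N))\le\Gamma/2$.

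Let $Z$ be a small set of live units. Each doomed member of $Z$ has at least $\Gamma/2$ fresh hubs in its private set. By (I), the other members together are close to at least $\Gamma$ available hubs per member. All these hubs are distinct and fresh, and they lie in $\Hub(Z)$.
\end{proof}

Thus every cleanup can be carried out. Between cleanups, the adversary may evict any live unit it likes.

\subsection{The Restocking Protocol}

In a round $t\le2r$, the adversary first answers the queries of the round. It then runs the protocol below at the front, and afterwards its mirror image at the back. Each query, each eviction, and each move listed in the protocol is one operation, followed by an update and, if needed, a cleanup.

Call an upper unit \emph{clean} if it is fresh and all units locked with it are fresh.

\begin{enumerate}
\item Choose a set $T$ of $Ns^{-19}/4$ clean plain upper units and a set $U$ of $|T|/K$ clean upper hubs, such that the set $F$ of units locked with a member of $T\cup U$ has size at most $3b$.
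\item Go through the units of $F$, skipping those that are no longer live. If the unit is ready, insert it into the old front stock. Otherwise, evict it.
\item Perform $|U|/2$ moves $\Extend(g,C,u)$ with $C\subseteq T$, $|C|=K$, and $u\in U$. The $|T|/2$ units of $T$ placed by these moves form the \emph{new stock}.
\item List the $b$ live lower units that have been involved in the most queries, counting all rounds. Go through the list, skipping units that are no longer live. If the unit is close to an empty slot of the new stock, insert it there. Otherwise, evict it.
\end{enumerate}

Step 1 is where the adversary gains slots. The new stock will have $K|T|/2=s^2b/8$ of them, while only $3b$ units must be placed to unlock it.

\begin{claim}\label{clm:choose}
The sets $T$ and $U$ in Step 1 exist.
\end{claim}

\begin{proof}
By \eqref{eq:degree}, at most $N/10+q+\Delta q\le N/2$ upper units fail to be clean. So there are at least $N/2$ clean plain upper units and at least $N/2$ clean upper hubs. Any choice of $U$ among the latter is locked with at most $\Delta|U|=Ns^{-16}/4\le b$ units.

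A clean plain upper unit has at most $\Delta$ locks. Since it is plain, the types of the units locked with it are all adjacent to its own type. By Claim~\ref{clm:types}(3), these types all lie in the random set $X$ with probability at least $s^{-19}/2$. Hence, for some outcome of $X$, this happens for at least $Ns^{-19}/4$ clean plain upper units. Choose $T$ among them. Every unit locked with a member of $T$ has its type in $X$, and there are at most $2N\mu(X)\le2b$ such lower units.
\end{proof}

\begin{claim}\label{clm:protocol}
Steps 2--4 can be carried out. The round contains at most $12\xi N$ evictions, which place at most $N/W^2$ units.
\end{claim}

\begin{proof}
We first bound the evictions made up to any point of the round. By Claim~\ref{clm:doomed}, cleanups account for at most $4\xi N$. No query is made during the protocol, so a unit of $F$ stays fresh while it is live. It is therefore evicted in Step 2 only if it is stranded. By Claim~\ref{clm:stranded}, this happens at most $2\xi N$ times on each side. Throughout Step 4, the new stock has at least $s^2b/8-b\ge b$ empty slots, and no unit evicted so far by that step is close to any of them. By Claim~\ref{clm:reach}(3), Step 4 makes at most $2\xi N$ evictions on each side. This gives at most $12\xi N$ evictions, placing at most $12\xi NW\le N/W^2$ units.

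All evictions are possible by Claim~\ref{clm:cleanup}. The insertions in Step 2 are legal because the units are ready. Those in Step 4 are legal because the new stock was placed after the latest query.

It remains to find each move of Step 3. After Step 2, the members of $T\cup U$ have no locks. Before the move, Step 3 has used less than half of $T$ and less than half of $U$. Any other placed member of $T\cup U$ was placed during an eviction. Since $N/W^2<|U|/2$, some $u\in U$ is live.

Let $A$ be the set of types having at least $K$ live members of $T$. These types contain at least $|T|/2-N/W^2-K2^d\ge|T|/4$ members of $T$, so $\mu(A)\ge|T|/(4N)>\xi$. At least $9N/10$ lower hubs are live. By Claim~\ref{clm:reach}(1), one of them has a type adjacent to some $a\in A$. Let $g$ be this hub, and let $C$ consist of $K$ live members of $T$ of type $a$.
\end{proof}

\paragraph{Bounding the Number of Placed Units.} We can now justify the standing assumption.

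\begin{claim}\label{clm:budget}
The round places at most $11b$ units. In particular, \eqref{eq:budget} always holds.
\end{claim}

\begin{proof}
Suppose that the round has placed at most $11b$ units before some operation. Since $W\le b$, assumption \eqref{eq:budget} holds through this operation and its update, so all the bounds above apply. Outside evictions, Steps 2, 3, and 4 place at most $3b$, $(K+2)|U|/2\le b$, and $b$ units at each end. Evictions place at most $N/W^2\le b$ units in total. So the count is still at most $11b$ after the operation.
\end{proof}

\subsection{Concluding the Lower Bound}\label{sec:conclude}

\begin{proof}[Proof of Lemma~\ref{lem:rounds}]
By Claim~\ref{clm:budget}, it suffices to verify (G1)--(G3) at the end of round $t$, for $1\le t\le2r$.

For (G1), give each live lower unit a counter equal to the number of queries that have involved it, and give each placed unit the counter zero. Each round raises these counters by at most $q$ in total, and its Step 4 resets the $b$ largest. By Claim~\ref{clm:cups}, every counter ends round $t$ with value at most
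\[
(q/b)(1+\ln(2r))=s^7(1+\ln(2r))\le\Delta.
\]
The upper side is symmetric.

Condition (G2) follows from (I), since at the end of the round no doomed unit is live and every available hub is live. For (G3), slots of a new stock are filled only in Step 4, so at least $s^2b/8-b\ge s^2b/20$ of them remain empty.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:complete}]
Consider the state after round $2r$. The front stocks of rounds $r+1,\dots,2r-1$ are disjoint and were placed after the last query. Together they have at least $(r-1)s^2b/20\ge sN/40$ slots. At most $N/10$ units are placed, so at least $3N$ of these slots are still empty.

Take a maximal matching between the live lower units and these empty slots, in which each matched unit is close to its slot. At least $N$ slots are unmatched, and no unmatched live lower unit is close to any of them. By Claim~\ref{clm:reach}(3), at most $2\xi N$ live lower units are unmatched. Match the live upper units to slots in the back in the same way.

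Now start round $2r+1$, with no queries and no restocking. Evict the unmatched units one at a time, skipping those that are no longer live, with updates and cleanups as usual. By Claim~\ref{clm:doomed}, this takes at most $8\xi N$ evictions, so \eqref{eq:budget} holds throughout. By Lemma~\ref{lem:evict}, these evictions fill slots only in hubs and in the stocks of round $2r$. The matched slots are therefore still empty.

Every remaining live unit is now matched. Insert each one into its slot, with no further updates or cleanups. By Claim~\ref{clm:consistent}, the result is a valid ordering that agrees with all answers. It starts with the first vertex placed in the front in round $0$.

This last step inserts at least one lower unit $x$, say into the unit $y$. Choose a second slot of $y$ and exchange the contents of the two slots. Since $y$ was placed after the last query, the new ordering arises from the same queries, answers, and moves, with different choices of slot inside $y$. By Claim~\ref{clm:consistent}, it too is valid and agrees with all answers. The two orderings differ in the vertex that precedes $x$.
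\end{proof}

\section{A Subquadratic Deterministic Algorithm}

We now prove Theorem~\ref{thm:upper}. The first step derandomizes the prediction repair algorithm of Lu et al.~\cite{LRSZ}. The certificates below, and their analysis through records of a random permutation, are theirs. We observe that the resulting tail bound is strong enough for a union bound over all orderings.

\begin{lemma}\label{lem:repair}
Given $G$ and a predicted orientation of its edges with $w$ errors, a deterministic algorithm can recover $\pi$ with $O(n\log n+w)$ queries.
\end{lemma}

\begin{proof}
Let $I_v$ be the set of predicted in-neighbors of $v$, and let $C_v\subseteq I_v$ consist of those that precede $v$ in $\pi$. For each $v$, fix a list of all unordered pairs from $I_v$, in an order chosen below.

The algorithm never repeats a query. It maintains a set $A$, initially empty, of vertices $v$ for which $C_v$ is known. The edges between $v$ and $I_v$ for $v\in A$, with their true directions, generate a partial order $<_A$. A \emph{certificate} for $v$ is a pair from $C_v$ that is incomparable in $<_A$.

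To \emph{test} a vertex $v\notin A$, scan its list. Skip each pair that is comparable in $<_A$ or contains a vertex that a query has shown to be outside $C_v$. For every other pair, query both edges to $v$, and stop if the pair is a certificate. If the scan ends without a certificate, then the members of $I_v$ not yet shown to be outside $C_v$ form a chain in $<_A$. Compare them with $v$ from the top down, until one precedes $v$ or none is left. This determines $C_v$, and we add $v$ to $A$.

The algorithm tests the vertices outside $A$ in a fixed order, and starts over whenever $A$ grows. A test adds $v$ exactly when $v$ has no certificate. The first vertex of $\pi$ outside $A$ has no certificate, because the vertices before it form a directed path inside $A$. So the algorithm reaches $A=V$, at which point it knows $\pi$. Moreover, the sequence of sets $A$ does not depend on the lists.

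Let $R_v$ be the number of distinct certificates found for $v$, and let $R=\sum_vR_v$. Each pair that is not skipped either is a certificate or reveals a new error. Each query along a chain, except the last, reveals a new error. So there are at most $2R+2w+n$ queries.

Fix $\pi$, and choose the lists independently and uniformly at random. Enumerate the pairs from $C_v$ as $p_1,\dots,p_j$, in decreasing order of the time at which they become comparable in $<_A$, with ties broken in a fixed way. At any time, the certificates for $v$ form a prefix of this sequence, and a test finds the one that comes first in the list. Hence $p_i$ is found only if it precedes all of $p_1,\dots,p_{i-1}$ in the list. These events are independent and have probabilities $1/i$. Since they depend only on the list of $v$,
\[
\E[2^R]\le\Big(\prod_{i=1}^{\binom n2}(1+1/i)\Big)^n\le n^{2n}.
\]
By Markov's inequality, $\Pr[R>3n\log_2n]<n^{-n}\le1/n!$. So one choice of lists gives $R\le3n\log_2n$ for every valid $\pi$. The algorithm finds such a choice by exhaustive search, which needs no queries.
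\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
If $m\le n\ln n$, query every edge. Otherwise, we use a fixed sample in the role of the coarse predictor of \cite{KPS}. Let $t=\lceil\sqrt{2mn\ln n}\,\rceil$. Two orderings that disagree on more than $t$ edges agree on $t$ independent random edges with probability less than $e^{-t^2/m}\le n^{-2n}$. By a union bound, some set of at most $t$ edges distinguishes every such pair of orderings.

Find such a set by exhaustive search and query it. Any ordering that agrees with the answers gives a prediction with at most $t$ errors. Lemma~\ref{lem:repair} then recovers $\pi$ with $O(n\log n+t)=O(\sqrt{mn\log n})$ further queries.
\end{proof}

\section{AI Disclosure}

The construction, proofs, and text of this paper were produced by an AI model, Claude, with \cite{KPS} as the starting point. The proofs have not been refereed or formally verified.

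\end{document}
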